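\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\sO}{\mathcal O}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
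\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Globally $+$-regular surfaces]{The classification of globally $+$-regular surface pairs in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the globally $+$-regular projective surface pairs over an algebraically closed field of any characteristic $p>0$. Apart from the globally $F$-regular pairs there is exactly one further class, which comes from Halphen surfaces of infinite index. We also show, in every dimension, that global $+$-regularity is detected on the complement of the divisor of any Frobenius splitting.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic $p>0$ there are two standard ways to recover the vanishing theorems of complex geometry. One is to ask that Frobenius splits along every divisor. This gives the globally $F$-regular varieties, which are of Fano type by a theorem of Schwede and Smith \cite{SS10}. The other is to ask that $\sO_X\to f_*\sO_Y$ splits for every finite cover $f\colon Y\to X$. This gives the globally $+$-regular varieties, also called splinters \cite{Bha12}. The second condition still makes sense in mixed characteristic, and Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek based their Minimal Model Program for arithmetic threefolds on it \cite{BMP23}.

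Their work leaves open which varieties satisfy the condition. Global $F$-regularity implies global $+$-regularity. They expect the converse \cite[Remark 6.16]{BMP23}, and they conjecture that globally $+$-regular projective schemes are of Fano type \cite[Conjecture 6.17]{BMP23}; see also \cite{OPTWX26}.

We give a complete answer for surface pairs in positive characteristic. There is no restriction on the singularities, on the coefficients of the boundary, or on $p$. Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

\begin{definition}\label{def:halphen}
A \emph{Halphen surface of infinite index} is a smooth projective rational surface $S$ with a reduced curve $D\in|-K_S|$ such that
\begin{enumerate}
\item[(H1)] $D$ is an ordinary elliptic curve or a cycle of rational curves (a nodal rational curve counts as a cycle), and
\item[(H2)] $D$ is the support of an effective nef divisor $F$ with $F^2=0$ and $\kappa(S,F)=0$.
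\end{enumerate}
The curves disjoint from $D$ can be contracted to rational double points (Lemma \ref{lem:S0}). Let $S\to S_0$ be this contraction. We call $S$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] the singularities of $S_0$ are strongly $F$-regular, and
\item[(A2)] the preimage of $D$ is connected in every Galois double cover of $S_0$.
\end{enumerate}
\end{definition}

Admissibility is a mild condition. Condition (A1) is automatic for $p>5$. Given (A1), condition (A2) can fail only if $p\ne2$ and $S$ has at least eight disjoint $(-2)$-curves (Remark \ref{rem:eight}).

\begin{theoremA}[Theorem \ref{thm:main}]
Let $X$ be a normal projective surface over $k$ with minimal resolution $\mu\colon S\to X$, and let $\Delta\ge0$ be a $\bQ$-divisor on $X$. Then $(X,\Delta)$ is globally $+$-regular if and only if one of the following holds.
\begin{enumerate}
\item $(X,\Delta)$ is globally $F$-regular.
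\item $S$ is an admissible Halphen surface of infinite index, $\lfloor\Delta\rfloor=0$, and $\Supp\Delta\subseteq\mu(D)$.
\end{enumerate}
In the first case $-K_X$ is big. In the second case $\kappa(X,-K_X)=0$.
\end{theoremA}

This determines exactly how far the two expectations of \cite{BMP23} hold for surfaces.

\begin{corollaryB}[Corollaries \ref{cor:positive} and \ref{cor:field}]
A globally $+$-regular projective surface pair $(X,\Delta)$ is globally $F$-regular as soon as $\kappa(X,-K_X)\ne0$ or $|-K_X|=\emptyset$. The two notions agree for all projective surface pairs over $k$ if and only if $k=\overline{\bF}_p$. The same condition on $k$ is necessary and sufficient for all globally $+$-regular projective surfaces over $k$ to be of Fano type.
\end{corollaryB}

One ingredient holds in every dimension. A globally $+$-regular variety is Frobenius split, and a splitting defines a boundary $\Gamma$ with $K_X+\Gamma\sim_{\bQ}0$.

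\begin{theoremC}[Theorem \ref{thm:open}]
Let $X$ be a normal variety over $k$, and let $\Gamma$ be the boundary of a Frobenius splitting. Then $X$ is globally $+$-regular if and only if $X\setminus\Supp\Gamma$ is. In that case $(X,c\Gamma)$ is globally $+$-regular for every rational $0\le c<1$.
\end{theoremC}

\subsection{Earlier work}
Singh proved that $\bQ$-Gorenstein splinter rings are $F$-regular \cite{Sin99}, extending work of Smith \cite{Smi94}. For projective varieties with $-K_X$ semiample, the corresponding statement appears in \cite[Theorem 1.4]{LFG26}. Proposition \ref{prop:semiample} is its version for pairs.

The closest earlier work is that of Krah and Vial on proper splinters \cite{KV23}. They show that certain special blow-ups of $\bP^2$ in nine points are not splinters \cite[Proposition 11.10]{KV23}, and they leave the very general blow-up open. Theorem A decides this case (Example \ref{ex:nine}).

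Several ideas are borrowed. The Zariski decomposition of the boundary of a splitting was used by Gongyo and Takagi \cite{GT16}. The proof of Theorem C adapts those of \cite[Theorem 3.9]{SS10} and \cite[Lemma 6.14]{BMP23}. Lemma \ref{lem:nef}(2) is a form of Totaro's theorem on three disjoint divisors \cite{Tot00}; see also \cite{BPS16}. The surfaces of Definition \ref{def:halphen} are variants of Sakai's generalized Halphen surfaces \cite{Sak01}. The dependence on a transcendental parameter is reminiscent of the example of Brenner and Monsky \cite{BM10}.

\subsection{Scope}
These results are narrower than the main theorems of \cite{BMP23}, and they fall short of a full description of global $+$-regularity. We obtain no classification in dimension three or more, and none in mixed characteristic.

\subsection{Technical notes}
\begin{enumerate}
\item Over an arbitrary $k$, a negative definite curve contracts a priori only to an algebraic space. Lemma \ref{lem:contract} shows that on a globally $+$-regular surface the contraction is projective.
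\item On a Halphen surface, the only obstruction to splitting a finite cover comes from an \'etale $\bZ/p$-torsor on $D$. Whether a cover can trivialize this torsor is governed by the number of connected components of the preimage of $D$.
\item There are at most two such components. The case of one component leads to (A1), and the case of two leads to (A2).
\end{enumerate}

\section{Preliminaries}

\emph{Varieties are integral and defined over $k$. A finite cover is a finite surjective morphism from a normal integral scheme. A pair $(X,\Delta)$ consists of a normal variety and an effective $\bQ$-divisor. Weil divisors are pulled back along finite covers by restricting to the regular locus of the base. We write $q=p^e$.}

\subsection{Splitting conditions}\label{ss:facts}
A pair $(X,\Delta)$ is \emph{globally $+$-regular} if $\sO_X\to f_*\sO_Y(\lfloor f^*\Delta\rfloor)$ splits for every finite cover $f\colon Y\to X$. It is \emph{globally $F$-regular} if for every effective divisor $E$ the map $\sO_X\to F^e_*\sO_X(\lceil(q-1)\Delta\rceil+E)$ splits for some $e>0$. We use the following facts.
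\begin{enumerate}
\item[(a)] Both properties survive decreasing $\Delta$. Global $F$-regularity implies global $+$-regularity \cite[Lemma 6.14]{BMP23}.
\item[(b)] Global $+$-regularity passes to open subsets, since finite covers extend by normalization. By reflexivity it can be checked outside a closed subset of codimension at least two. It therefore passes to images under proper birational morphisms.
\item[(c)] Let $g\colon X'\to X$ be a birational morphism of normal projective varieties with $K_{X'}+\Delta'=g^*(K_X+\Delta)$ and $\Delta'\ge0$. Then each of the two properties passes from $(X,\Delta)$ to $(X',\Delta')$; see \cite[Proposition 6.28]{BMP23} and \cite[Proposition 2.11]{HX15}.
\item[(d)] Let $X$ be projective and globally $+$-regular. Then $X$ is pseudo-rational, $H^i(X,\sO_X)=0$ for $i>0$, and every finite cover of $X$ that is \'etale in codimension one is globally $+$-regular \cite[Propositions 6.10, 6.13, 6.20]{BMP23}. If $X$ is a surface, it thus has rational singularities and is $\bQ$-factorial \cite{Lip69}.
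\item[(e)] The local rings of a globally $+$-regular variety are splinters. A Gorenstein local ring of a variety is a splinter if and only if it is strongly $F$-regular \cite{Smi94,Sin99}.
\end{enumerate}

Suppose that $X$ is projective of dimension $d$. Serre duality identifies the dual of $H^d(X,\mathcal F)$ with $\Hom(\mathcal F,\omega_X)$. This translates the two definitions as follows (cf.\ \cite[Lemma 4.8, Proposition 6.8]{BMP23}).

\begin{lemma}\label{lem:dual}
Let $\eta$ generate the one-dimensional space $H^d(X,\sO_X(K_X))$.
\begin{enumerate}
\item $(X,\Delta)$ is globally $+$-regular if and only if $\eta$ has nonzero image in $H^d(Y,\sO_Y(\lfloor f^*(K_X+\Delta)\rfloor))$ for every finite cover $f\colon Y\to X$.
\item $(X,\Delta)$ is globally $F$-regular if and only if for every effective divisor $E$ there is $e>0$ such that $\eta^q$ is nonzero in $H^d(X,\sO_X(qK_X+\lceil(q-1)\Delta\rceil+E))$.
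\end{enumerate}
\end{lemma}

A splitting $\varphi$ of $\sO_X\to F_*\sO_X$ corresponds to an effective Weil divisor $(p-1)\Gamma\sim(1-p)K_X$. We call $\Gamma$ the \emph{boundary} of $\varphi$. The following properties are standard \cite{BK05,SS10}.
\begin{enumerate}
\item[(f)] The iterate $\varphi^e$ extends to a map $F^e_*\sO_X((q-1)\Gamma)\to\sO_X$.
\item[(g)] The pair $(X,\Gamma)$ is log canonical \cite[Theorem 3.3]{HW02}.
\item[(h)] Splittings push forward along proper birational morphisms. Conversely, $\varphi$ lifts to any proper birational model over $X$ on which the crepant pullback of $\Gamma$ is effective, and that pullback is its boundary.
\item[(i)] If $X$ is smooth and $\Gamma$ is a reduced divisor, then $\Gamma$ is Frobenius split.
\end{enumerate}

\subsection{Killing cohomology by finite covers}

\begin{theorem}[{Bhatt, \cite[Theorem 1.5]{Bha12}}]\label{thm:bhatt}
Let $h\colon Y\to T$ be a proper morphism of Noetherian $\bF_p$-schemes. There is a finite surjective morphism $\pi\colon Y'\to Y$ such that $\mathbf Rh_*\sO_Y\to\mathbf R(h\pi)_*\sO_{Y'}$ factors through $(h\pi)_*\sO_{Y'}$.
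\end{theorem}

When $Y$ is a variety, we may replace $Y'$ by the normalization of a dominant component.

\begin{theorem}[{Smith, \cite{Smi95}}]\label{thm:smith}
Let $R$ be a finitely generated $\mathbb N$-graded domain of dimension $n$ with $R_0=k$, and let $\xi\in H^n_{\fm}(R)$ be homogeneous. Suppose that $c\xi^q=0$ for some $0\ne c\in R$ and all $q\gg0$. Then $\xi$ maps to zero in $H^n_{\fm}(R')$ for some module-finite $\mathbb N$-graded extension domain $R'$.
\end{theorem}

Smith states this for ideals generated by homogeneous parameters: their tight closure equals their graded plus closure. The form above follows by writing $H^n_\fm(R)$ as a colimit of quotients by such ideals, as in \cite{Smi94}.

\subsection{Nef divisors of square zero}

\begin{lemma}\label{lem:nef}
Let $T$ be a smooth projective surface, and let $F\ne0$ be an effective nef divisor with $F^2=0$.
\begin{enumerate}
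\item If $M\cdot F=0$ for some semiample $M\not\equiv0$, then $F$ is semiample. Consequently, either $\kappa(F)=0$, or $F$ is semiample and $\kappa(F)=1$.
\item If $\kappa(F)=0$, then $\Supp F$ has at most two connected components.
\item If $\kappa(F)=0$, $T$ is rational and $K_T\cdot F=0$, then $\sO_F(F)$ is not torsion and $|K_T+F_{\red}|\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $F\cdot C=0$ for every component $C$ of $F$.

(1) The Hodge index theorem gives $M^2=0$. So $M$ defines a fibration onto a curve, and $F$ is supported in fibers. By Zariski's lemma, $F$ is a positive rational combination of fibers. Hence it is semiample.

If $\kappa(F)>0$, let $M\ne0$ be the moving part of some $|mF|$. Then $M$ is nef and $M\cdot F=0$. Hence $M^2=0$, so $|M|$ is free and the first assertion applies.

(2) Suppose that $F_1,F_2,F_3$ are the parts of $F$ supported on three different connected components. They are nef, of square zero, and mutually orthogonal. By the Hodge index theorem there are integers $a,b>0$ such that $L=\sO_T(aF_1-bF_2)$ lies in the abelian variety $A=\Pic^0(T)_{\red}$. If $L$ were torsion, we would have $\kappa(F)\ge\kappa(F_1)\ge1$. So the identity component $B$ of the Zariski closure of $\bZ L$ is a nonzero abelian variety.

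Consider the composite $\alpha\colon T\to A^\vee\to B^\vee$ of the Albanese map with the surjection dual to $B\subseteq A$. It is not constant. Let $\widetilde C$ be the normalization of a component of $F_3$. Since $L|_{\widetilde C}$ is trivial, the restriction map $B\to\Pic^0(\widetilde C)$ is zero. This says that $\alpha$ is constant on $\widetilde C$. Now apply (1) to $F_3$ and the pullback under $\alpha$ of an ample divisor. We get $\kappa(F_3)=1$, a contradiction.

(3) For $m\ge0$ we have $\chi(mF)=1$, $h^0(mF)=1$ and $h^2(mF)=0$. Hence $h^1(mF)=0$. The sequence
\[
0\to\sO_T((m-1)F)\to\sO_T(mF)\to\sO_F(mF)\to0
\]
then gives $H^0(F,\sO_F(mF))=0$ for all $m\ge1$. So $\sO_F(F)$ is not torsion.

Suppose that $H^1(F_{\red},\sO)=0$. Then every line bundle on $F_{\red}$ of degree zero on each component is trivial. A line bundle on $F$ that is trivial on $F_{\red}$ is killed by a power of $p$. So $\sO_F(F)$ would be torsion. Therefore
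\[
0\ne H^1(F_{\red},\sO)\cong H^2(T,\sO_T(-F_{\red}))\cong H^0(T,\sO_T(K_T+F_{\red}))^\vee.\qedhere
\]
\end{proof}

\section{Frobenius splittings and globally \texorpdfstring{$+$}{+}-regular pairs}

The results of this section hold in every dimension.

\begin{theorem}\label{thm:open}
Let $X$ be a normal variety, let $\varphi$ be a Frobenius splitting with boundary $\Gamma$, and set $U=X\setminus\Supp\Gamma$. The following are equivalent.
\begin{enumerate}
\item $U$ is globally $+$-regular.
\item $X$ is globally $+$-regular.
\item $(X,c\Gamma)$ is globally $+$-regular for every rational $0\le c<1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Only (1)$\Rightarrow$(3) needs proof. Let $f\colon Y\to X$ be a finite cover. A splitting over $U$ gives a $K(X)$-linear map $\rho\colon K(Y)\to K(X)$ with $\rho(1)=1$. Put $G=(p-1)\Gamma$. Since $f_*\sO_Y$ is coherent, we have $\rho(f_*\sO_Y)\subseteq\sO_X(mG)$ for some $m$. Checking at the points of codimension one, we obtain
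\[
\rho\big(f_*\sO_Y(f^*E)\big)\subseteq\sO_X(E+mG)
\]
for every Weil divisor $E$ on $X$.

As $c<1$, we can choose $q=p^e$ with $\lceil qc\Gamma\rceil+mG\le(q-1)\Gamma$. Define
\[
\psi\colon K(Y)\to K(X),\qquad \psi(y)=\varphi^e\big(\rho(y^q)\big).
\]
This map is $K(X)$-linear and $\psi(1)=1$. Let $y$ be a local section of $f_*\sO_Y(\lfloor cf^*\Gamma\rfloor)$. Then $y^q$ is a section of $f_*\sO_Y(f^*\lceil qc\Gamma\rceil)$, so $\rho(y^q)$ is a section of $\sO_X((q-1)\Gamma)$. By \S\ref{ss:facts}(f), $\psi(y)$ is a section of $\sO_X$. Thus $\psi$ is the required splitting.
\end{proof}

\begin{proposition}\label{prop:semiample}
Let $(X,\Delta)$ be a projective globally $+$-regular pair of dimension $d\ge1$ such that $-(K_X+\Delta)$ is $\bQ$-Cartier and semiample. Then $-(K_X+\Delta)$ is big and $(X,\Delta)$ is globally $F$-regular.
\end{proposition}

\begin{proof}
Let $h\colon X\to T$ be the contraction with $-(K_X+\Delta)\sim_\bQ h^*A$ and $A$ ample. By extracting roots we find finite covers $T'\to T$ and $f\colon Y\to X$, a compatible morphism $h'\colon Y\to T'$, and a line bundle $M$ on $T'$ such that $f^*(K_X+\Delta)$ is a Cartier divisor with sheaf $h'^*M$. Apply Theorem \ref{thm:bhatt} to $h'$. The pullback map from $H^d(Y,h'^*M)$ to the resulting cover of $Y$ factors through $H^d$ of a coherent sheaf on $T'$. By Lemma \ref{lem:dual}(1) this map is nonzero, so $\dim T=d$.

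Thus $h$ is birational, and it is crepant for $(T,h_*\Delta)$. By \S\ref{ss:facts}(b) and (c) we may assume that $-(K_X+\Delta)$ is ample.

Choose a finite cover $f\colon Y\to X$ such that $L=-f^*(K_X+\Delta)$ is Cartier. Put $R=\bigoplus_{n\ge0}H^0(Y,\sO_Y(nL))$, and let
\[
\xi\in H^d(Y,\sO_Y(-L))=[H^{d+1}_\fm(R)]_{-1}
\]
be the image of $\eta$. Let $R'$ be a module-finite $\mathbb N$-graded extension domain of $R$. The normalization $Y'$ of $\Proj R'$ is a finite cover of $Y$. Pullback from $H^d(Y,\sO_Y(-L))$ to $Y'$ factors through $[H^{d+1}_\fm(R')]_{-1}$. So $\xi$ is nonzero in $H^{d+1}_\fm(R')$ by Lemma \ref{lem:dual}(1). Theorem \ref{thm:smith} now shows that for each $0\ne c\in R$ we have $c\xi^q\ne0$ for infinitely many $q$.

Given an effective divisor $E$ on $X$, choose a homogeneous $c\ne0$ whose zero divisor $Z$ on $Y$ satisfies $Z\ge f^*(E+\lceil\Delta\rceil)$. For every $q$ we have
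\[
f^*\big(qK_X+\lceil(q-1)\Delta\rceil+E\big)\le-qL+Z.
\]
Hence the map $\eta\mapsto c\xi^q$ factors through $H^d(X,\sO_X(qK_X+\lceil(q-1)\Delta\rceil+E))$. We conclude by Lemma \ref{lem:dual}(2).
\end{proof}

\section{Halphen surfaces of infinite index}

\begin{setting}
In this section $S$ is a Halphen surface of infinite index, with $D$ and $F$ as in Definition \ref{def:halphen}.
\end{setting}

Since $D$ and $F$ have the same support, $\kappa(S,-K_S)=0$. In particular, $D$ is determined by $S$.

\begin{lemma}\label{lem:S0}
Only finitely many irreducible curves on $S$ are disjoint from $D$. They are contracted by a crepant birational morphism $S\to S_0$ onto a projective surface with rational double points.
\end{lemma}

\begin{proof}
We claim that any finite set of such curves is negative definite. Otherwise it supports a divisor $Z\ne0$ with $Z^2\ge0$. Passing to the positive or the negative part, we may take $Z$ effective. As $Z\cdot F=0$, the Hodge index theorem gives $Z\equiv aF$ with $a\in\bQ_{>0}$. Since $S$ is rational, $Z\sim_\bQ aF$. This contradicts $\kappa(F)=0$.

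So there are fewer than $\rho(S)$ such curves. Each has $K_S$-degree zero and is therefore a $(-2)$-curve. The contraction exists by \cite{Art62}.
\end{proof}

We regard $D$ and $F$ also as divisors in the smooth locus of $S_0$. Then $\omega_{S_0}\cong\sO_{S_0}(-D)$ and $H^i(S_0,\sO_{S_0})=0$ for $i>0$. Moreover, every curve on $S_0$ meets $D$.

\begin{lemma}\label{lem:cyclic}
Let $g\colon S'\to S_0$ be a Galois cover of prime degree $\ell$ whose group has no fixed point over $D$. Then $g$ is \'etale in codimension one. If $\ell=p$, then \textup{(A1)} fails.
\end{lemma}

\begin{proof}
The image of the fixed locus is closed and disjoint from $D$, so it is finite. This proves the first assertion.

Suppose that $\ell=p$. The Artin--Schreier sequence gives $H^1_{\text{\'et}}(S_0,\bZ/p)\subseteq H^1(S_0,\sO_{S_0})=0$. So $g$ is not \'etale, and there is a fixed closed point $y$. Put $x=g(y)$. The extension $\sO_x\subseteq\sO_y$ is finite and \'etale in codimension one. Hence the trace generates $\Hom_{\sO_x}(\sO_y,\sO_x)$ as an $\sO_y$-module. For $b\in\sO_y$ we have $\Tr(b)\equiv pb=0$ modulo $\fm_y$. So the extension does not split, and $\sO_x$ is not strongly $F$-regular.
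\end{proof}

\begin{theorem}\label{thm:halphen}
The surface $S_0$ is globally $+$-regular if and only if $S$ is admissible.
\end{theorem}

\begin{proof}
Assume first that $S_0$ is globally $+$-regular. Condition (A1) follows from \S\ref{ss:facts}(e). Suppose that $S'\to S_0$ is a Galois double cover in which the preimage $D'$ of $D$ is disconnected. The involution exchanges the two connected components, so the cover is \'etale in codimension one by Lemma \ref{lem:cyclic}. Hence $\omega_{S'}\cong\sO_{S'}(-D')$ and
\[
h^1(S',\sO_{S'})=h^1(S',\sO_{S'}(-D'))\ge h^0(D',\sO_{D'})-1\ge1.
\]
This contradicts \S\ref{ss:facts}(d). So (A2) holds.

Conversely, assume that $S$ is admissible. The connecting map
\[
H^1(D,\sO_D)\to H^2(S_0,\sO_{S_0}(-D))=H^2(S_0,\omega_{S_0})
\]
is an isomorphism of one-dimensional spaces. By (H1), Frobenius acts bijectively on $H^1(D,\sO_D)$. So this space is spanned by the class $\tau$ of a connected \'etale $\bZ/p$-torsor $\widetilde D\to D$. For a finite cover $f\colon Y\to S_0$, write $D_Y=D\times_{S_0}Y$. Suppose, for a contradiction, that $S_0$ is not globally $+$-regular.

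\begin{claim}
There is a Galois cover $f\colon Y\to S_0$ such that the torsor $\widetilde D$ becomes trivial over $D_Y$.
\end{claim}

\begin{proof}[Proof of claim]
By Lemma \ref{lem:dual}(1) there is a finite cover $Y$ such that $\tau$ maps to zero in $H^2(Y,\sO_Y(-D_Y))$. The image of $\tau$ in $H^1(D_Y,\sO_{D_Y})$ therefore comes from $H^1(Y,\sO_Y)$. By Theorem \ref{thm:bhatt} we may enlarge $Y$ so that this image is zero.

The map $z\mapsto z^p-z$ is surjective on the finite $k$-algebra $H^0(D_Y,\sO_{D_Y})$. Hence $H^1_{\text{\'et}}(D_Y,\bZ/p)\to H^1(D_Y,\sO_{D_Y})$ is injective, and the torsor is trivial over $D_Y$.

Enlarge $Y$ again so that $K(Y)$ is a normal extension of $K(S_0)$. Let $Y_s$ be the normalization of $S_0$ in the maximal separable subextension. Then $Y_s\to S_0$ is Galois, and $D_Y\to D_{Y_s}$ is a universal homeomorphism. So the torsor is already trivial over $D_{Y_s}$.
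\end{proof}

Let $G$ be the Galois group of this cover. It acts transitively on the fibers of $f$. Since $D$ is connected, it also acts transitively on the connected components of $D_Y$.

The pullback of $F$ to a resolution of $Y$ is effective and nef, with square zero and Iitaka dimension zero. By Lemma \ref{lem:nef}(2), $D_Y$ has at most two connected components. If it had two, the stabilizer $H$ of one of them would have index two, and $Y/H\to S_0$ would violate (A2). Thus $D_Y$ is connected.

Choose a trivialization of the torsor, that is, a morphism $\sigma\colon D_Y\to\widetilde D$ over $D$. Since $D_Y$ is connected, any two trivializations differ by an element of $\bZ/p$. So there is a homomorphism $\chi\colon G\to\bZ/p$ with
\begin{equation}\label{eq:chi}
\sigma(gy)=\sigma(y)+\chi(g)\qquad(g\in G,\ y\in D_Y).
\end{equation}

Suppose that $\chi=0$. Then the closed set $\sigma(D_Y)$ meets each closed fiber of $\widetilde D\to D$ in exactly one point. Its $p$ translates partition $\widetilde D$, which is impossible because $\widetilde D$ is connected. So $\chi$ is surjective, and $S'=Y/\ker\chi$ is a Galois cover of $S_0$ of degree $p$.

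Suppose that $g\in G$ fixes the image in $S'$ of a closed point $y\in D_Y$. Then $gy=hy$ for some $h\in\ker\chi$, and \eqref{eq:chi} gives $\chi(g)=0$. So the Galois group of $S'$ has no fixed point over $D$. By Lemma \ref{lem:cyclic}, this contradicts (A1).
\end{proof}

\begin{remark}\label{rem:eight}
Rational double points are strongly $F$-regular for $p>5$ \cite{Har98}, so (A1) is then automatic. For $p=2$, Lemma \ref{lem:cyclic} shows that (A1) implies (A2).

Now let $p$ be odd, and suppose that $S'\to S_0$ violates (A2). The normalization $T$ of $S$ in $K(S')$ is branched along a reduced sum $C_1+\dots+C_n\sim2L$ of curves contracted to $S_0$. Intersecting with $C_i$ shows that each $C_i$ meets an even number of the others. Their dual graph is a forest, so they are disjoint. Hence $T$ is smooth and
\[
\chi(\sO_T)=2+\tfrac12L\cdot(L+K_S)=2-\tfrac n4.
\]
We have $h^2(\sO_T)=0$, since $K_T$ has negative degree on the pullback of an ample divisor of $S_0$. As in the proof above, $h^1(\sO_T)\ge h^1(\sO_{S'})\ge1$. Therefore $n\ge8$.
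\end{remark}

\section{The classification}

\subsection{Contractions and the Zariski decomposition}

\begin{lemma}\label{lem:contract}
Let $X$ be a globally $+$-regular normal projective surface, and let $C\subseteq X$ be a curve with negative definite intersection matrix. Then there is a birational morphism $g\colon X\to\overline X$ onto a normal projective surface whose exceptional locus is $C$.
\end{lemma}

\begin{proof}
Let $S\to X$ be a resolution. The exceptional curves and the strict transform of $C$ together form a negative definite configuration. By \cite[Corollary 6.12]{Art70} it contracts to a normal algebraic space $\overline X$. The map $S\to\overline X$ factors through a morphism $g\colon X\to\overline X$. We first show that $R^1g_*\sO_X=0$.

Let $W\to\overline X$ be \'etale, with $W$ a connected affine scheme. Then $X_W=X\times_{\overline X}W$ is a normal variety, \'etale over $X$ and proper over $W$. By Theorem \ref{thm:bhatt} there is a finite cover $T\to X_W$ that kills $H^1(X_W,\sO)$. Let $Y$ be the normalization of $X$ in a finite normal extension $L$ of $K(X)$ containing $K(T)$.

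Each connected component of $Y\times_XX_W$ is normal. Its function field is $L$, viewed as an extension of $K(X_W)$ through some $K(X)$-embedding. Since $L$ is normal over $K(X)$, this embedding extends to $K(T)$. So $Y\times_XX_W\to X_W$ factors through $T$, and the map
\[
H^1(X_W,\sO)\to H^1(Y\times_XX_W,\sO)
\]
is zero. It is also injective, because $\sO_X\to\sO_Y$ splits. Hence $R^1g_*\sO_X=0$.

As $X$ has rational singularities, the first direct image of $\sO_S$ on $\overline X$ vanishes too. So every nonzero effective divisor $Z$ on $S$ that is contracted to $\overline X$ satisfies $H^1(Z,\sO_Z)=0$, and thus $p_a(Z)\le0$. By \cite[Theorem 2.3]{Art62}, $\overline X$ is projective.
\end{proof}

\begin{proposition}\label{prop:zariski}
Let $(X,\Delta)$ be a globally $+$-regular projective surface pair. Then $-(K_X+\Delta)$ is pseudo-effective. Let $-(K_X+\Delta)=P+N$ be its Zariski decomposition. If $P^2>0$ or if $P$ is semiample, then $(X,\Delta)$ is globally $F$-regular.
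\end{proposition}

\begin{proof}
Frobenius is a finite cover, so $\sO_X\to F^e_*\sO_X(\lfloor q\Delta\rfloor)$ splits. By duality,
\begin{equation}\label{eq:eff}
\big|(1-q)K_X-\lfloor q\Delta\rfloor\big|\ne\emptyset\qquad\text{for all }q=p^e.
\end{equation}
Dividing by $q$ and letting $q\to\infty$ proves the first assertion.

Suppose that $P^2>0$. By the Hodge index theorem, the curves of $P$-degree zero are finite in number and negative definite. Contract them by Lemma \ref{lem:contract}. The image is globally $+$-regular, hence $\bQ$-factorial, and $P$ is the pullback of its own pushforward. That pushforward is ample by the Nakai--Moishezon criterion. So $P$ is semiample in both cases.

Now let $g\colon X\to\overline X$ contract $\Supp N$, and put $\overline\Delta=g_*\Delta$. Then
\[
K_X+\Delta+N=-P=g^*(K_{\overline X}+\overline\Delta).
\]
The pair $(\overline X,\overline\Delta)$ is globally $+$-regular, and $-(K_{\overline X}+\overline\Delta)$ is semiample. By Proposition \ref{prop:semiample} this pair is globally $F$-regular. By \S\ref{ss:facts}(c) and (a), so are $(X,\Delta+N)$ and $(X,\Delta)$.
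\end{proof}

\subsection{The case without boundary}

\begin{proposition}\label{prop:noboundary}
Let $X$ be a normal projective surface that is globally $+$-regular but not globally $F$-regular. Then its minimal resolution $\mu\colon S\to X$ is an admissible Halphen surface of infinite index.
\end{proposition}

\begin{proof}
Choose a Frobenius splitting $\varphi$ of $X$ with boundary $\Gamma$. Let $\Gamma=P+N$ be the Zariski decomposition. Both $P$ and $N$ are effective. By Proposition \ref{prop:zariski}, $P^2=0$ and $P$ is not semiample. In particular $P\ne0$.

Let $F$ be an integral multiple of $\mu^*P$. It is effective and nef, and $F^2=0$. We have $K_S\cdot F=0$, because $K_X\cdot P=-(P+N)\cdot P=0$. By Lemma \ref{lem:nef}(1), $\kappa(F)=0$.

Write $K_S+\Gamma_S=\mu^*(K_X+\Gamma)$. As $\mu$ is the minimal resolution,
\[
\Gamma_S\ge\mu^*\Gamma\ge\mu^*P.
\]
So $\Gamma_S$ is effective and its support contains $\Supp F$. In particular $\varphi$ lifts to $S$, and all plurigenera of $S$ vanish. Also $H^1(S,\sO_S)=H^1(X,\sO_X)=0$. By Castelnuovo's criterion, $S$ is rational.

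Put $D=F_{\red}$. By Lemma \ref{lem:nef}(3) there is a divisor $G\in|K_S+D|$. Then $G+\Gamma_S\sim_\bQ D$. Since $\kappa(D)=0$, this forces $G+\Gamma_S=D$. So $\Gamma_S$ is integral. It has positive coefficient along every component of $D$, and therefore
\[
\Gamma_S=D,\qquad G=0,\qquad K_S+D\sim0.
\]

The curve $D$ is connected, because $H^1(S,\sO_S(-D))=H^1(S,\omega_S)=0$. It is nodal, because $(S,D)$ is log canonical. Its dualizing sheaf is trivial by adjunction. So it is an elliptic curve or a cycle of rational curves. In the first case it is ordinary, since it is Frobenius split by \S\ref{ss:facts}(i). Thus $S$ is a Halphen surface of infinite index.

It remains to prove admissibility. Let $E\not\subseteq D$ be a $\mu$-exceptional curve. Then $D\cdot E=-K_S\cdot E\le0$, so $E$ is disjoint from $D$ and is contracted to $S_0$. Hence the complement of finitely many points in $S_0\setminus D$ is isomorphic to an open subset of $X$. By \S\ref{ss:facts}(b), $S_0\setminus D$ is globally $+$-regular.

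The splitting $\varphi$ descends from $S$ to $S_0$, where its boundary is $D$. By Theorem \ref{thm:open}, $S_0$ is globally $+$-regular. By Theorem \ref{thm:halphen}, $S$ is admissible.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:main}
Let $(X,\Delta)$ be a projective surface pair, and let $\mu\colon S\to X$ be the minimal resolution. Then $(X,\Delta)$ is globally $+$-regular if and only if either
\begin{enumerate}
\item $(X,\Delta)$ is globally $F$-regular, or
\item $S$ is an admissible Halphen surface of infinite index, $\lfloor\Delta\rfloor=0$, and $\Supp\Delta\subseteq\mu(D)$.
\end{enumerate}
In case \textup{(1)} the divisor $-K_X$ is big. In case \textup{(2)} we have $|-mK_X|=\{m\mu_*D\}$ for all $m\ge1$.
\end{theorem}

\begin{proof}
In case (1) the pair is globally $+$-regular, and $X$ is of Fano type by \cite[Theorem 4.3]{SS10}.

Suppose next that $S$ is any Halphen surface of infinite index, and put $D_X=\mu_*D$. This divisor is nonzero because $D$ is not negative definite, and its support is $\mu(D)$ because $D$ is connected. Using the numerical pullback and the minimality of $\mu$, we have $-\mu^*K_X\le-K_S$. Hence $h^0(X,-mK_X)\le h^0(S,-mK_S)=1$, and so
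\begin{equation}\label{eq:unique}
|-mK_X|=\{mD_X\}\qquad\text{for all }m\ge1.
\end{equation}

Assume (2). By Theorem \ref{thm:halphen}, $S_0$ is globally $+$-regular. By \S\ref{ss:facts}(c) and (b), so are $S$ and $X$. In particular $X$ has a Frobenius splitting, and its boundary is $D_X$ by \eqref{eq:unique}. We have $\Delta\le cD_X$ for some rational $c<1$. By Theorem \ref{thm:open}, $(X,\Delta)$ is globally $+$-regular.

Conversely, assume that $(X,\Delta)$ is globally $+$-regular. Then so is $X$.

If $X$ is globally $F$-regular, then it is of Fano type. By the base point free theorem for surfaces (see \cite[Section 2.6]{BMP23}), every nef $\bQ$-divisor on $X$ is then semiample. Proposition \ref{prop:zariski} gives (1).

If $X$ is not globally $F$-regular, then $S$ is an admissible Halphen surface of infinite index by Proposition \ref{prop:noboundary}. Comparing \eqref{eq:eff} with \eqref{eq:unique} gives $\lfloor q\Delta\rfloor\le(q-1)D_X$ for all $q$. Hence $\Supp\Delta\subseteq\Supp D_X$ and $\lfloor\Delta\rfloor=0$. This is (2).
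\end{proof}

\section{Applications and examples}

\begin{corollary}\label{cor:positive}
Let $(X,\Delta)$ be a globally $+$-regular projective surface pair. Suppose that $\kappa(X,-K_X)\ne0$, or that $|-K_X|=\emptyset$, or that $k=\overline{\bF}_p$. Then $(X,\Delta)$ is globally $F$-regular.
\end{corollary}

\begin{proof}
Each hypothesis excludes case (2) of Theorem \ref{thm:main}. For the first two this follows from \eqref{eq:unique}. For the third, every numerically trivial line bundle on a projective curve over $\overline{\bF}_p$ is torsion. On a Halphen surface of infinite index, however, $\sO_F(F)$ is numerically trivial and not torsion, by Lemma \ref{lem:nef}(3).
\end{proof}

\begin{example}\label{ex:nine}
Let $S$ be the blow-up of $\bP^2$ in nine smooth points of a cubic that is either irreducible and nodal, or smooth and ordinary. Let $D$ be the strict transform of the cubic, and assume that $\Pic S\to\Pic D$ is injective.

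Then $\sO_D(D)$ has degree zero and is not torsion, so $\kappa(D)=0$. No curve is disjoint from $D$, so $S=S_0$. By Remark \ref{rem:eight}, $S$ is admissible. Thus $(S,cD)$ is globally $+$-regular for all rational $0\le c<1$, and these are the only globally $+$-regular pairs on $S$.

If $k$ is uncountable, the hypothesis holds for nine very general points. This is the case left open in \cite{KV23}. Blowing up a tenth point outside $D$ gives a surface without anticanonical plurisections, which is not globally $+$-regular by \eqref{eq:eff}. So the very general blow-up of $\bP^2$ in $n$ points is globally $+$-regular exactly when $n\le9$.
\end{example}

\begin{corollary}\label{cor:field}
The following are equivalent.
\begin{enumerate}
\item $k=\overline{\bF}_p$.
\item Every globally $+$-regular projective surface pair over $k$ is globally $F$-regular.
\item Every globally $+$-regular projective surface over $k$ is of Fano type.
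\end{enumerate}
\end{corollary}

\begin{proof}
Corollary \ref{cor:positive} and \cite[Theorem 4.3]{SS10} give (1)$\Rightarrow$(2)$\Rightarrow$(3).

If $k\ne\overline{\bF}_p$, choose multiplicatively independent $t_1,\dots,t_9\in k^\times$. Identify the smooth locus of a nodal cubic with $k^\times$, taking a flex as the origin, and blow up the points $t_i$. The restriction map $\Pic S\to\Pic D=\bZ\times k^\times$ is
\[
aH-\sum m_iE_i\longmapsto\Big(3a-\sum m_i,\ \prod t_i^{-m_i}\Big),
\]
which is injective. By Example \ref{ex:nine}, $S$ is globally $+$-regular and $\kappa(S,-K_S)=0$. So (3) fails.
\end{proof}

Finally, condition (A2) cannot be omitted from Theorem A.

\begin{example}
Let $p$ be odd and $k\ne\overline{\bF}_p$. Let $E$ be an ordinary elliptic curve, and let $L\in\Pic^0(E)$ be non-torsion. The surface $S'=\bP(\sO_E\oplus L)$ compactifies an extension of $E$ by $\mathbb G_m$, and its boundary consists of two disjoint sections. Inversion in this group extends to an involution of $S'$. The involution exchanges the two sections, has eight fixed points, and preserves the invariant two-form.

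The quotient $S_0$ therefore has eight points of type $A_1$, and the image $D\cong E$ of the two sections is anticanonical. We have $H^1(S_0,\sO_{S_0})=0$, and $\sO_D(D)\cong L^{\pm1}$ is not torsion. So the minimal resolution is a Halphen surface of infinite index. It has Picard number ten, so the eight exceptional curves are the only curves disjoint from $D$. It satisfies (A1), but the cover $S'\to S_0$ violates (A2). Hence $S_0$ is not globally $+$-regular.
\end{example}

\end{document}
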